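\documentclass[12pt]{amsart}
\usepackage[french,english]{babel}
\usepackage{amssymb,times,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Cr}{C^*_{red}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\wt}{\widetilde}


\begin{document}

\title{Small cancellation, computability, and Baum--Connes essentialness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the non-vanishing of the index of a closed spin manifold in the $K$-theory of the reduced group $C^*$-algebra admits no homological description. In each dimension $n\geq4$, the vanishing of this index on essential manifolds encodes every $\Sigma_3$ set of integers. It follows that the Baum--Connes conjecture cannot be repaired by substituting any effectively presented theory for its left-hand side. The proof contains a new and short construction of groups whose assembly map is not rationally injective.
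\end{abstract}

\maketitle

\begin{otherlanguage}{french}
\begin{center}
{\bf Petite simplification, calculabilit\'e et non-annulation de l'indice r\'eduit}
\end{center}
\begin{abstract}
L'annulation de l'indice d'une vari\'et\'e spin ferm\'ee dans la $K$-th\'eorie de la $C^*$-alg\`ebre r\'eduite de son groupe fondamental code tout ensemble $\Sigma_3$ d'entiers. Aucune th\'eorie effectivement pr\'esent\'ee ne peut donc remplacer le membre de gauche de la conjecture de Baum--Connes.
\end{abstract}
\end{otherlanguage}

\section{Introduction and statement of results}\label{s:intro}

The fundamental class of a closed spin manifold has one image in the homology of the fundamental group, and another in the $K$-theory of its reduced $C^*$-algebra. The second was long expected to be a purely topological invariant. Now that the Baum--Connes conjecture has failed, one would like to know which topological invariant, if any, it does compute. We prove that there is none, in a precise sense: whether it vanishes is a question of strictly greater logical complexity than any question about finite cycles and their fillings.

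\subsection*{Essentialness}

Let $M$ be a closed connected spin manifold with fundamental group $\pi$. It is \emph{essential} if its fundamental class is non-zero in $H_*(B\pi;\Q)$. Write $\alpha(M)$ for the image of its Dirac class under
\[
K_*(M)\longrightarrow K_*(B\pi)\stackrel{\mu}{\longrightarrow}K_*(\Cr\pi)\ .
\]

\begin{defn}[\cite{HKRS}]
The manifold $M$ is \emph{Baum--Connes essential} if $\alpha(M)\neq0$.
\end{defn}

Hanke, Kotschick, Roe and Schick \cite{HKRS} showed that enlargeable spin manifolds are Baum--Connes essential. Their argument avoids the Baum--Connes conjecture, according to which $\alpha(M)$ would have infinite order exactly when some higher $\hat A$-genus is non-zero.

OpenAI \cite{OAI} has since constructed a finitely generated torsion-free group in which a $2$-torus has infinite order in homology and is killed by $\mu$. Building on this, Nowak disproved the reduced stable Gromov--Lawson--Rosenberg conjecture; see the account in \cite[Section~1]{MWXYZ}. On the geometric side the damage has been repaired: Ma, Wang, Xie, Yu and Zhu \cite{MWXYZ} proved that stable positive scalar curvature is decided by the Dirac class in $KO^\pi_*(\underline E\pi)$. One might hope to repair the analytic side as well, by dividing $K_*(B\pi)$ by suitable geometric relations. Our results exclude this.

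\subsection*{Computability}

A set of integers is $\Sigma_1$ if it is recursively enumerable, and $\Sigma_{j+1}$ if it is recursively enumerable relative to a $\Sigma_j$ set. Complements of $\Sigma_j$ sets are called $\Pi_j$. This hierarchy is strict \cite{Soare}. Inessentialness is a $\Sigma_1$ condition, because a bounding chain is a finite certificate. Here is our main result.

\begin{thm}\label{t:main}
Let $n\geq4$ and let $A\subset\N$ be a $\Sigma_3$ set. There is an algorithm which produces from $i\in\N$ a closed connected triangulated spin $n$-manifold $M_i$ with the following properties.

{\rm (1)} $M_i$ is essential, and its index in $K_*(C^*_{max}\pi_1(M_i))$ has infinite order.

{\rm (2)} If $i\in A$, then $\alpha(M_i)=0$.

{\rm (3)} If $i\notin A$, then $\alpha(M_i)$ has infinite order.
\end{thm}

So Baum--Connes essentialness cannot be decided even with an oracle for all $\Sigma_2$ questions. These include the word problem, and the vanishing and equality of homology and bordism classes of finitely presented groups.

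The manifolds $M_i$ are bordant to tori, and for tori the level $\Sigma_3$ is exact. Let $\beta=[P]-[Q]$ be a Bott generator of $K_0(C^*\Z^2)$, with $P\in M_2(C^*\Z^2)$ and $Q=\mathrm{diag}(1,0)$. For commuting elements $x,y$ of a group $\Gamma$, let $\beta(x,y)\in K_0(\Cr\Gamma)$ be its image. Up to sign, this is the index of the torus defined by $x$ and $y$.

\begin{thm}\label{t:complete}
The set of finite group presentations, together with two commuting words $x,y$ such that $\beta(x,y)=0$, is $\Sigma_3$-complete.
\end{thm}

\begin{cor}\label{c:norepair}
Suppose that to each finite presentation of a group $\Gamma$ we assign an abelian group $E(\Gamma)$, and to each pair of commuting words an element $b(x,y)\in E(\Gamma)$. Suppose that an algorithm with access to the halting problem enumerates a presentation of $E(\Gamma)$ and computes $b(x,y)$. Then for some $\Gamma$ there is no injective homomorphism $E(\Gamma)\to K_0(\Cr\Gamma)$ which takes every $b(x,y)$ to $\beta(x,y)$. The same holds after tensoring with $\Q$.
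\end{cor}

No functoriality, excision or homotopy invariance is assumed of $E$. Earlier non-computability results concern $\ell^2$-cohomology \cite{Gra}, the reduced norm \cite{Gol}, and the $K$-theory of general computably presented $C^*$-algebras \cite{EGMM}. They do not address the assembly map.

\subsection*{The construction}

A single counterexample does not yield these theorems. We need one in which the vanishing of the index depends on infinitely many relations, which can be imposed one batch after another.

\begin{thm}\label{t:tower}
There are epimorphisms $G_1\to G_2\to\cdots$ of finitely generated groups with uniformly recursively enumerable presentations, and commuting elements $x,y\in G_1$, such that $\beta(x,y)$ has infinite order in every $K_0(\Cr G_N)$ but vanishes for the direct limit $G_\infty$. The torus of $x$ and $y$ has infinite order in $H_2(G_\infty;\Z)$.
\end{thm}

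We use no result of \cite{OAI}, but we owe the plan of the proof to that paper. This includes cancelling a Bott class along a tower of expanders, carrying it by a voltage cover, and splitting the Cayley graph into disjoint parts of sheets and a forest. Placing expanders in groups goes back to Gromov \cite{Gro} and Osajda \cite{Osa}.

In \cite{OAI} the forest is controlled by keeping the alphabet very small, which requires an intricate labelling. Our new ingredient is to attach a finite group to each edge, in such a way that these groups commute along a sheet while those of competing edges are free. The size of the alphabet then becomes irrelevant, and the argument is short and effective. The price is that our groups have torsion.

We do not settle the main problem that remains in this area, the rational injectivity of the assembly map for the maximal group $C^*$-algebra. Our estimates use freeness in the regular representation and say nothing about it.

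\section{Marked groups}\label{s:marked}

To keep track of the homology class of the torus, we work with central extensions.

\begin{defn}
A \emph{marked group} is a countable group $\wt G$ with two elements $x,y$ whose commutator $z$ is central and of infinite order. We put $G=\wt G/\langle z\rangle$. Morphisms are homomorphisms preserving $x$ and $y$. We call $\wt G$ \emph{tame} if it has a morphism to a marked group $\wt G'$ for which $G'$ is exact.
\end{defn}

Taking commutators with $x$ and $y$ shows that they generate a Heisenberg group in $\wt G$ and a copy of $\Z^2$ in $G$. The class of the extension in $H^2(G;\Z)$ takes the value $\pm1$ on this torus. We write $\beta_G=\beta(x,y)\in K_0(\Cr G)$. If $\beta_G=0$, then the same is true for every marked group containing $\wt G$.

Exactness is equivalent to property A. It is inherited by subgroups, finite products, increasing unions, amalgams and HNN extensions \cite[Chapter~5]{BO}. The next lemma adapts the twisting argument of Hanke and Schick \cite{HS}.

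\begin{lem}\label{l:tame}
If $\wt G$ is tame, then $\beta_G$ has infinite order.
\end{lem}

\begin{proof}
Let $f\colon\wt G\to\wt G'$ be a morphism with $G'$ exact. We may assume that it is onto. Let $\lambda_t$ be the representation of $\wt G$ induced from the character $z\mapsto e^{2\pi it}$. Using a section pulled back from $G'$, we realize it on $\ell^2(G)$. Then $g$ takes $\delta_h$ to $e^{2\pi itm}\delta_{gh}$, where the integer $m$ depends only on $g$ and $f(h)$. We claim that
\begin{equation}\label{e:usc}
\limsup_{t\to0}\|\lambda_t(a)\|\leq\|\lambda_0(a)\|
\end{equation}
for all matrices $a$ over $C^*_{max}\wt G$. It suffices to treat matrices over $\C[\wt G]$.

Property A provides a finite set $E\subset G'$ and functions $\varphi_j$ on $G'$, each supported in a right translate of $E$, such that $\sum_j\varphi_j^2=1$ and such that $\sum_j|\varphi_j(f(g)h)-\varphi_j(h)|^2$ is as small as we like, for all $h$ and all $g$ in the support of $a$. Pull these functions back to $G$. Then $\sum_j\varphi_j\lambda_t(a)\varphi_j$ is close to $\lambda_t(a)$, uniformly in $t$. Right translations commute with $\lambda_t$, so the norm of this sum is at most that of the compression of $\lambda_t(a)$ to $f^{-1}(E)$. The compression involves only finitely many integers $m$, and is therefore norm continuous in $t$. This proves \eqref{e:usc}.

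Lift $P$ to a self-adjoint matrix over the $C^*$-algebra of the Heisenberg group. For small $t$, its image under $\lambda_t$ is close to a projection $P_t$ over the rotation algebra, and the canonical trace of $P_t$ is $1\pm t$ \cite{Ell}. Suppose that $q\beta_G=0$ with $q\geq1$. Then a unitary over $\Cr G$ conjugates a stabilization of $P^{\oplus q}$ to one of $Q^{\oplus q}$. Lift it to $C^*_{max}\wt G$. By \eqref{e:usc}, the same stabilizations of $P_t^{\oplus q}$ and $Q^{\oplus q}$ are equivalent over $\lambda_t(C^*_{max}\wt G)$ for small $t$. Their traces differ by $\pm qt$, a contradiction.
\end{proof}

\begin{lem}\label{l:higman}
There is an algorithm which converts a recursively enumerable presentation of a marked group $\wt G$ into a finite presentation of a marked group $\wt\Gamma\supset\wt G$. If $\wt G$ is tame, then so is $\wt\Gamma$.
\end{lem}

\begin{proof}
We follow the usual embedding theorems \cite[IV.3, IV.7]{LS}, keeping $z$ central. Let $g_0=1,g_1,g_2,\ldots$ be the generators. Amalgamate $\wt G$ with $\langle z\rangle\times\langle a,b\rangle$ over $\langle z\rangle$, where $\langle a,b\rangle$ is free. Add a stable letter which commutes with $z$ and conjugates $a^{-j}ba^j$ to $g_jb^{-j}ab^j$ for all $j\geq0$. The result is finitely generated. The construction makes sense for any values of the $g_j$, so it can be performed in the target of a morphism, and it preserves exactness modulo $z$. Hence it preserves tameness.

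We may thus assume that $\wt G=\Phi/R$ with $\Phi$ free of finite rank. The effective form of Higman's theorem gives a finite presentation $\Phi'/R'$ with $\Phi\subset\Phi'$ and $R=\Phi\cap R'$. The fibre product $\Psi\subset\Phi'\times\Phi'$ over $\Phi'/R'$ is finitely generated. Therefore
\[
J=\langle\,\Phi'\times\Phi',\,t\mid [t,\Psi]=1\,\rangle
\]
is finitely presented, and it is exact. By Britton's lemma, $\Phi\times1$ and its conjugate by $t$ generate a subgroup $L\cong\Phi*_R\Phi$. Let $\phi\colon L\to\wt G$ be the quotient map on the first factor and trivial on the second. Define $\wt\Gamma$ as the HNN extension of $J\times\wt G$ in which a letter $s$ conjugates $(l,z^j)$ to $(l,\phi(l)z^j)$ for $l\in L$ and $j\in\Z$.

A word $w\in R$ represents the same element in both factors of $L$. Conjugating both expressions by $s$ shows that $w=1$ in $\wt G$. So the relations of $\wt G$ follow from the finitely many others, and $\wt\Gamma$ is finitely presented. A morphism $\wt G\to\wt G'$ extends to the analogous HNN extension of $J\times\wt G'$. Modulo $z$, this is an HNN extension of $J\times G'$, which is exact if $G'$ is.
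\end{proof}

The following statement is proved in Sections~\ref{s:shifts}--\ref{s:proof}. By Lemma~\ref{l:tame} it implies Theorem~\ref{t:tower}.

\begin{prop}\label{p:central}
There are uniformly recursively enumerable sets of relators $\mathcal R_1\subset\mathcal R_2\subset\cdots$ on a fixed finite set of generators, such that each $\mathcal R_N$ presents a tame marked group $\wt G_N$, and their union presents a marked group $\wt G_\infty$ with $\beta_{G_\infty}=0$.
\end{prop}

\section{Proofs of Theorems~\ref{t:main} and~\ref{t:complete}}\label{s:main}

Let $A$ be a $\Sigma_3$ set. Being infinite is a $\Pi_2$-complete property of recursively enumerable sets \cite{Soare}. So there are uniformly recursively enumerable sets $I_{i,j}$ such that $i\in A$ if and only if $I_{i,j}$ is infinite for some $j$. Put $N(i,j)=1+|I_{i,j}|\in\N\cup\{\infty\}$.

For fixed $i$, amalgamate all the groups $\wt G_{N(i,j)}$ over their Heisenberg subgroups. This marked group has a recursively enumerable presentation, uniformly in $i$: whenever a new element of $I_{i,j}$ appears, we begin listing the next set of relators in the $j$-th factor. Embed it in a finitely presented marked group $\wt\Gamma_i$ by Lemma~\ref{l:higman}.

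If $i\in A$, then $\wt\Gamma_i$ contains $\wt G_\infty$, and $\beta_{\Gamma_i}=0$. If $i\notin A$, then all factors are tame. Their amalgam maps to a marked group whose quotient by $z$ is an amalgam of exact groups over $\Z^2$. So $\wt\Gamma_i$ is tame, and $\beta_{\Gamma_i}$ has infinite order.

\begin{proof}[Proof of Theorem~\ref{t:complete} and Corollary~\ref{c:norepair}]
We have just reduced every $\Sigma_3$ set to the set in question. For the upper bound, fix a close approximation $P_0$ of $P$ over $\Q(\sqrt{-1})[\Z^2]$. Then $\beta(x,y)=0$ if and only if, after stabilizing, some matrix $u$ over $\Q(\sqrt{-1})[\Gamma]$ makes $u^*u-1$, $uu^*-1$ and $uP_0-Qu$ all have norm at most $1/100$. A norm bound is a statement about all finitely supported rational vectors, each instance of which can be decided from the word problem. It is therefore $\Pi_2$, and the existence of $u$ is $\Sigma_3$.

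In the corollary, both the vanishing of $b(x,y)$ and its being torsion are $\Sigma_2$ conditions. If the homomorphisms existed for all the $\Gamma_i$, then every $\Sigma_3$ set would be $\Sigma_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $\pi=\Gamma_i\times\Z^{n-2}$, and map $T^n$ to $B\pi$ using $x$, $y$ and the second factor. Add a copy of $S^1\times S^{n-1}$ for each generator of $\Gamma_i$. Since $n\geq4$, finitely many spin surgeries on circles, read off from the presentation, produce a manifold $M_i$ with fundamental group $\pi$. It is spin bordant to $T^n$ over $B\pi$.

By bordism invariance and the product formula, $\alpha(M_i)$ is, up to sign, the product of $\beta_{\Gamma_i}$ with the top class in $K_*(C^*\Z^{n-2})$. Multiplication by this class is injective, which gives (2) and (3). The fundamental class is detected by the class of the extension $\wt\Gamma_i\to\Gamma_i$ times $n-2$ classes of degree one. So $M_i$ is essential, and its maximal index has infinite order by \cite[Theorem~1.2]{HS}.
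\end{proof}

\section{An algebra of weighted shifts}\label{s:shifts}

We first kill the Bott class in an auxiliary $C^*$-algebra. Let $F=\bigoplus_{j\geq1}\FF_2$, and let $F_k$ be the span of the first $k$ basis vectors. The group $\GL_k=\GL(F_k)$ acts on $F$, fixing the other basis vectors. Put
\[
\Lambda=\Z^2\times\bigcup_k\GL_k\ ,
\]
where $\Z^2=\langle x,y\rangle$ acts trivially on $F$. For a character $\chi$ of a finite group $F_\chi$, let $p_\chi\in\C[F_\chi]$ be the corresponding projection. Matrix units are written $E_{k,l}$, and $\N=\{1,2,\ldots\}$.

\begin{defn}
A \emph{weighted shift} is an operator $a=\sum_kE_{k,k+\delta}\otimes a(k)$ on the Hilbert module $\ell^2(\N)\otimes C^*(F\rtimes\Lambda)$, where $\delta\in\Z$ and $a(k)$ is a computable sequence of the following kind. For some constant $C$, each $a(k)$ is either zero or equal to $p_\chi\lambda$, where $F_\chi\subset F_{k+C}$ has rank at least $k-C$ and $\lambda\in\Z^2\times\GL_{k+C}$.
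\end{defn}

Products and adjoints of weighted shifts are weighted shifts, so their closed linear span is a $C^*$-algebra $\cB$. We regard $C^*\Z^2$ as the subalgebra $E_{1,1}\otimes C^*\Z^2$. Every unitary representation of $F\rtimes\Lambda$ on a Hilbert space $\mathcal H$ gives a representation of $\cB$ on $\ell^2(\N)\otimes\mathcal H$.

\begin{prop}\label{p:swindle}
The class $\beta$ maps to zero in $K_0(\cB)$.
\end{prop}

\begin{proof}
Identify the characters of $F_k$ with vectors in $\FF_2^k$. Let $p_k$ and $p_k'$ be the projections of $(0,\ldots,0)$ and $(1,0,\ldots,0)$. Then
\[
p_k=p_{k+1}+f_{k,1}\ ,\qquad p_k'=f_{k,2}+f_{k,3}\ ,\qquad f_{k,3}=p'_{k+1}\ ,
\]
where the $f_{k,j}$ belong to the three non-trivial characters of $F_{k+1}$ supported on the first and last coordinates. An element of order three in $\GL_{k+1}$ permutes them.

Let $p,p',p^+,f_j$ and $w$ be the diagonal operators with $k$-th entries $p_k,p_k',p_{k+1},f_{k,j}$ and $x^{2^k-1}$. For one of these projections $f$, and a monomial $u$ in $x$ and $w$, let $\beta(u;f)$ be the image of $\beta$ under the homomorphism $C^*\Z^2\to\cB$ defined by $uf$ and $yf$. It is additive in $f$. It is also additive in $u$, as one sees in $K_0(C^*\Z^3)$. The $f_j$ are equivalent through weighted shifts commuting with $x,y,w$. Hence
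\begin{align*}
\beta(x;p)+\beta(w;p')&=\beta(x;p^+)+\beta(x;f_1)+\beta(w;f_2)+\beta(w;f_3)\\
&=\beta(x;p^+)+\beta(xw^2;f_3)\ .
\end{align*}
The $k$-th entry of $xw^2$ is $x^{2^{k+1}-1}$. So the partial isometry $\sum_kE_{k+1,k}\otimes(p_{k+1}+p'_{k+1})$ in $\cB$ identifies the last expression with the first one, less its summand at $k=1$. That summand is therefore zero. It equals $\beta$, because $p_1+p_1'=1$ and the first entry of $w$ is $x$.
\end{proof}

\begin{cor}\label{c:near}
There are a finite set $\cW$ of weighted shifts and a number $\epsilon_0>0$ with the following property. Let $\rho$ be a representation of $\cB$, and let $\mathcal A$ be a unital $C^*$-algebra of operators on the same space. Suppose that $\mathcal A$ contains $\rho(C^*\Z^2)$ and has distance at most $\epsilon_0$ from $\rho(a)$ for all $a\in\cW$. Then $\rho_*\beta=0$ in $K_0(\mathcal A)$.
\end{cor}

\begin{proof}
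A unitary $u$ over the unitization of $\cB$ conjugates a stabilization of $P$ to one of $Q$. Approximate it by a matrix of linear combinations of $1$ and finitely many weighted shifts. For small $\epsilon_0$, there is then a matrix over $\mathcal A$ close to $\rho(u)$. It is invertible and nearly conjugates the two projections.
\end{proof}

We fix $\cW$, and enlarge it to contain $E_{1,1}\otimes x$, $E_{1,1}\otimes y$, and two diagonal shifts whose $k$-th entries are $p_k$ times a pair of generators of $\GL_k$. We also fix $\epsilon=\min(\epsilon_0/5,1/2)$.

\section{Graphs and sheets}\label{s:sheets}

\subsection{Outline of the proof of Proposition~\ref{p:central}}

We replace each $k\in\N$ by a finite set $Y_k$, and each entry of a weighted shift by an expander between two such sets. The resulting graph $T$ carries operators $\hat a$ which are close to $a$ on the constant vectors and small on their complement. Small cancellation theory places a covering of $T$, and all its translates, inside a group. These translates are the sheets.

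The sheets overlap heavily. Nevertheless, after removing a small part of each they become disjoint, and the edges left over form a forest. The disjoint parts carry a representation of $\cB$, which is not equivariant. Freeness makes the contribution of the forest small, so this representation comes close to the reduced group $C^*$-algebra, and Corollary~\ref{c:near} applies.

\subsection{The graph}

The vertex set of $T$ is the disjoint union of the \emph{levels} $Y_k=\{1,\ldots,k^2\}$, and $o$ is the vertex of $Y_1$. Each edge $e$ is oriented from $s(e)$ to $t(e)$. It carries a \emph{voltage} $\lambda_e\in\Lambda$, a weight $w_e$, and a finite $\FF_2$-vector space $U_e$ with a character $\chi_e$ and a homomorphism $\iota_e\colon U_e\to F$. It also has a \emph{name}, and distinct edges with the same initial vertex, or the same terminal vertex, have distinct names. There are two kinds of edges.
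\begin{itemize}
\item For $k\geq2$, a \emph{tree edge} joins $j\in Y_k$ to the residue of $j$ in $Y_{k-1}$. It has trivial voltage and $U_e=0$. Four names suffice for these edges.
\item For $a\in\cW$ and each non-zero entry $a(k)=p_\chi\lambda$, there is a non-empty \emph{bundle} of edges of \emph{type} $a$ from $Y_k$ to $Y_{k+\delta}$. They satisfy $\lambda_e=\lambda$, $\iota_e(U_e)\subset F_\chi$ and $\chi_e=\chi\circ\iota_e$.
\end{itemize}
Let $V\colon\ell^2(\N)\to\ell^2(T)$ take $\delta_k$ to the positive constant unit vector on $Y_k$, and put
\[
\hat a=\sum_{e\text{ of type }a}w_e\,E_{s(e),t(e)}\otimes\iota_e(p_{\chi_e})\lambda_e\ .
\]
Let $\Theta=T\times\Lambda$ be the covering in which the edge $(e,\mu)$ runs from $(s(e),\mu)$ to $(t(e),\mu\lambda_e)$. It is connected, because the tree edges span $T$ and the voltages generate $\Lambda$.

\begin{prop}\label{p:graph}
Put $d=\lceil300\epsilon^{-2}\rceil$. There are a computable graph $T$ of this form, an immersion of $T$ onto a finite oriented graph $B$, a finite set of \emph{private} vertices containing $o$, an integer $r$, and a function $\ell\geq1$ on the non-private vertices, such that the following hold.

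{\rm (1)} $\|\hat a-VaV^*\|\leq\epsilon$ for all $a\in\cW$.

{\rm (2)} The name, type, $w_e$, $U_e$ and $\chi_e$ of an edge depend only on its image in $B$. No other vertex has the same image as a private one. Edges of type $a$ with a non-private endpoint have $w_e=1/d$ and $U_e=\FF_2^r$, and use at most $d$ names. The graph $B$ has at most $2^{r/2-1}$ edges.

{\rm (3)} Define a \emph{piece} to be a non-private vertex, or a reduced path with the same image in $B$ as a different path. A piece starting at $v$ has length less than $\ell(v)$.

{\rm (4)} For non-private $v$, the ball of radius $100\ell(v)$ about $v$ is a tree on which $\ell\leq2\ell(v)$. It contains at most $\epsilon^2|Y_k|$ vertices of each $Y_k$. If $(e,\mu)$ runs over the edges of a lift of this ball to $\Theta$, then the maps $\mu\circ\iota_e$ define an injection $\bigoplus U_e\to F$.
\end{prop}

\begin{proof}
Let $k_0$ be a large power of two, chosen last. Other constants do not depend on it. Put
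\[
\eta=\epsilon/4\ ,\quad r=\lceil k_0^{1/4}\rceil\ ,\quad\Delta=2d|\cW|+5\ ,\quad g(k)=\frac{\log k}{100\log\Delta}\ .
\]

\emph{The bundles.} For $k\leq k_0$, take a complete bipartite graph with weights $(|Y_k||Y_{k+\delta}|)^{-1/2}$, individual names, $U_e=F_\chi$ and $\iota_e=\mathrm{id}$. This represents the entry $a(k)$ exactly.

For $k>k_0$, put $m=\min(|Y_k|,|Y_{k+\delta}|)$ and take the graphs of $d$ independent uniform permutations of $\{1,\ldots,m\}$. An edge is named by $a$ and the number of its permutation. Put $w_e=1/d$ and $U_e=\FF_2^r$. Let $\chi_e$ be trivial if $\chi$ is, and a fixed non-trivial character otherwise. Choose the $\iota_e$ independently and uniformly subject to $\chi\circ\iota_e=\chi_e$. Thus the images of the basis vectors are independent, each uniform in a coset of $\ker\chi$.

These random edges and the tree edges form a graph $T'$ of degree at most $\Delta$. Delete every random edge which starts in some $Y_k$ and lies on a cycle of length at most $g(k)$ in $T'$. What remains, with the complete bundles, is $T$. Every cycle of $T'$ contains a random edge, so in $T$ the ball of radius $g(k)/5$ about a vertex of level $k\geq2k_0$ is a tree. It has at most $\Delta k^{1/100}$ edges.

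Consider the following bad events at a level $k>k_0$.

(a) For some bundle, the mean $W$ of the $d$ permutation matrices has distance more than $\eta$ from the projection $J$ onto the constants. The mean of $d$ free generators has reduced norm less than $2/\sqrt d<\eta/2$ \cite{AO}. By \cite{CGTV}, a fixed self-adjoint polynomial in random permutation matrices of size $m$, restricted to the complement of the constants, exceeds its free norm by a fixed amount with probability $O(1/m)$. Applied to $W^*W$, this bounds the probability of (a) by $O(k^{-2})$.

(b) More than $k^{3/2}$ vertices of $Y_k$ lie on cycles of length at most $g(k)$ in $T'$. A cycle through a given vertex is specified by one of $O(k^{1/100})$ sequences of names and directions. Expose its random edges in turn. The last one has to hit a prescribed vertex, which has probability $O(k^{-2})$. By Markov's inequality, (b) has probability $O(k^{-7/5})$.

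(c) For some bundle and some character $\psi\neq\chi$ of $F_\chi$, more than $\eta^2m$ edges satisfy $\psi\circ\iota_e=\chi_e$. Each edge does so independently with probability at most $2^{-r}$, and there are $O(2^k)$ characters. By Hoeffding's inequality, (c) has probability $O(2^ke^{-ck^2})$ for some $c>0$.

(d) We have $k\geq2k_0$, and the injectivity in (4) fails for the ball of radius $g(k)/5$ about some vertex of $Y_k$. Given the permutations, this concerns at most $k^{1/3}$ independent vectors, each uniform in a set of at least $2^{k/2}$ elements. The probability is $O(2^{-k/3})$.

For large $k_0$ these probabilities sum to less than $1$. Each event is decidable from finitely many choices, and the tails of the sum have computable bounds. So the conditional expectation of the number of bad events, given finitely many choices, is a computable real number. Making the choices one at a time while keeping it below $1$, we obtain a computable $T$ for which no bad event occurs.

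\emph{The norm estimate.} A non-negative matrix which is entrywise at most $W$ and is supported on $q$ rows has norm at most $\eta+\sqrt{q/m}$. The part of $\hat a$ belonging to a bundle is $\sum_\psi W_\psi\otimes p_\psi\lambda$, where $W_\psi$ records the surviving edges with $\psi\circ\iota_e=\chi_e$. By (c), $\|W_\psi\|\leq2\eta$ for $\psi\neq\chi$. By (a) and (b), $\|W_\chi-J\|\leq3\eta$. Since $|Y_{k+\delta}|/|Y_k|\to1$, the matrix $J$ is within $\eta$ of $VE_{k,k+\delta}V^*$. The norm in (1) is the supremum of the errors over $k$, so (1) follows.

\emph{The colouring.} This step follows \cite{Osa,EG}. The private vertices are those of level less than $4k_0$. For $2^j\geq4k_0$, let $T_j$ be the subgraph spanned by the levels in $[2^{j-1},2^{j+2})$. Put $\ell_j=\lceil\kappa j\rceil$, where the rational constant $0<\kappa<1$ is so small that $100\ell_j\leq g(2^{j-1})/5$. Set $\ell=\ell_j$ on the levels in $[2^j,2^{j+1})$. Then (4) holds.

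We choose colourings $c_j$ of the vertices of the $T_j$ successively, from a fixed set of $h$ colours, such that:
\begin{itemize}
\item[$(*)$] for $i\leq j$, no reduced path of length $\ell_i$ in $T_i$ has the same names, directions and colours as a different path in $T_j$.
\end{itemize}
Given the earlier colourings, choose $c_j$ uniformly at random. A violation is an event $Z$ associated with a pair of simple paths, and it involves $|Z|\leq2\ell_i+2$ vertices of $T_j$. It has probability at most $h^{-\ell_i/3}$. This is clear for $i<j$. For $i=j$, corresponding vertices of the two paths are distinct, and at least a third of these pairs can be chosen mutually disjoint.

Since $T_i$ has at most $8^{i+2}$ vertices, a given vertex $v$ is involved in at most $C_1^{\ell_i}$ events of index $i$, for a constant $C_1$. For a large constant $h$ we get
\[
\sum_{Z\ni v}2^{|Z|}\,\mathbb P(Z)\leq\sum_i\bigl(16C_1h^{-1/3}\bigr)^{\ell_i}\leq\tfrac12\ .
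\]
The Lov\'asz local lemma, with weights $2^{|Z|}\mathbb P(Z)$, gives a colouring satisfying $(*)$. We find one by exhaustive search.

Give each private vertex a colour of its own. Colour every other vertex $v$ by the set of pairs $(j\bmod6,c_j(v))$ with $v\in T_j$. The vertices of $B$ are these colours. The image of an edge consists of the colours of its endpoints and the data listed in (2). Then $B$ has at most $k_0^6\leq2^{r/2-1}$ edges, and (2) holds. Finally, a path of length $\ell_j$ starting at a level in $[2^j,2^{j+1})$ lies in $T_j$. A path with the same image lies in a single $T_{j'}$ with $j'\equiv j\bmod6$, and $(*)$ forces the two paths to coincide. This proves (3).
\end{proof}

\subsection{Sheets}

Put $\Pi=\pi_1(B,o)$, and let $H$ be its quotient by the normal closure of $\pi_1\Theta$. Let $X\to B$ be the covering with deck group $H$. A \emph{sheet} is a lift $\Theta\to X$, up to the action of $\Lambda$ on $\Theta$. Every edge of $X$ lies in a sheet.

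A path in $\Theta$ or $X$ is called a piece if it has the same image in $B$ as a piece of $T$. Subpaths of pieces are pieces, and pieces contain no private vertices. A path lying in two different sheets is a piece. By Proposition~\ref{p:graph}(3) and (4), a piece $\sigma$ contained in a simple closed path of length $L$ in $\Theta$ satisfies
\begin{equation}\label{e:sc}
|\sigma|+1\leq L/200\ .
\end{equation}
So $\Theta$, labelled by the edges of $B$, satisfies Gruber's condition $Gr'(1/6)$. It defines the free product of $H$ with a free group, whose Cayley graph is a tree of copies of $X$. We use the following standard facts.
\begin{itemize}
\item Sheets are isometrically embedded and convex \cite[Lemma~2.15]{GS}.
\item Every closed path in $X$ bounds a diagram whose faces are simple closed paths in sheets and whose interior arcs are pieces \cite[Lemma~2.13]{Gru}.
\item If such a diagram is a disc with more than one face, then it has two \emph{shells}. A shell is a face whose boundary consists of one arc of the boundary of the disc and at most three interior arcs. This is Greendlinger's lemma \cite[Theorem~9.4]{MW}.
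\end{itemize}
Fix any base vertex $v_0$ of $X$.

\begin{lem}\label{l:geodesics}
Let $\gamma,\gamma'$ be geodesics starting at $v_0$.

{\rm (1)} Suppose that they meet a sheet $S$ only in their endpoints $u\neq u'$. Then $u$ and $u'$ are joined by a piece in $S$. Moreover, some sheet contains terminal segments of both geodesics which are not pieces.

{\rm (2)} Suppose that they end at the same vertex or edge midpoint, arriving from different directions. Then some sheet contains terminal segments of both, neither of which is a concatenation of four or fewer pieces, even after its last edge or half-edge is removed.
\end{lem}

\begin{proof}
For (1), choose a path $\sigma$ in $S$ from $u$ to $u'$ and a diagram for $\gamma\sigma\gamma'^{-1}$, with as few faces as possible and then with $\sigma$ as short as possible. No face belonging to $S$ has an edge on $\sigma$, since we could reroute $\sigma$ around it. So the arcs which faces share with $\sigma$ are pieces. Also $\sigma$ is simple in the diagram. Together with the parts of $\gamma$ and $\gamma'$ after their last common vertex $v$ in the diagram, it bounds a disc.

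If this disc is a single face, consider that face. Otherwise consider a shell whose outer arc does not contain $v$ in its interior. Let $L$ be its perimeter. Its boundary consists of at most four pieces, a subpath of $\gamma$ and a subpath of $\gamma'$. Each of these geodesic subpaths has length at most $L/2$. By \eqref{e:sc}, each therefore has length at least $(\frac12-\frac4{200})L$. In particular both occur, and neither is a piece. So the outer arc contains all of $\sigma$, which proves (1).

For (2), apply the same argument to the bigon $\gamma\gamma'^{-1}$, without $\sigma$. It gives a face containing terminal segments of length at least $(\frac12-\frac3{200})L$, and \eqref{e:sc} finishes the proof.
\end{proof}

Fix a spanning tree of $X$ consisting of geodesics $\gamma_v$ from $v_0$. In each sheet $S$ choose a vertex $g_S$ closest to $v_0$, and write $|S|$ for its distance from $v_0$. Let $N(S)$ be the set of vertices reached from $g_S$ by a concatenation of one, two or three pieces in $S$. It is empty if $g_S$ is private. Otherwise it contains $g_S$ and lies within distance $6\ell(g_S)$ of it. Let $D(S)$ consist of the other vertices of $S$. An edge of $S$ is \emph{deep in $S$} if both endpoints lie in $D(S)$, and \emph{near in $S$} otherwise. The near edges lie in a ball as in Proposition~\ref{p:graph}(4).

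\begin{lem}\label{l:deep}
{\rm (1)} If a vertex of $D(S')$ lies in another sheet $S$, then it lies in $N(S)$. In particular the sets $D(S)$ are disjoint. The sheet $S'$ is determined by $S$ and satisfies $|S'|<|S|$. We call it the \emph{parent} of $S$.

{\rm (2)} An edge which is not deep in any sheet belongs to the spanning tree.
\end{lem}

\begin{proof}
(1) Let $v\in D(S')\cap S$. The geodesic $\gamma_v$ enters $S$ at a vertex $u$ and $S'$ at a vertex $u'$, and by convexity it does not leave them again. By Lemma~\ref{l:geodesics}(1), $u$ equals $g_S$ or is joined to it by a piece, and similarly for $u'$. The part of $\gamma_v$ after both entries is a piece. Since $v\notin N(S')$, the vertex $u'$ comes strictly before $u$, and the segment between them is not a piece. Hence $v\in N(S)$, and $S'$ contains a terminal segment of $\gamma_u$ which is not a piece.

If $u\neq g_S$, then Lemma~\ref{l:geodesics}(1) gives a sheet containing such segments of both $\gamma_u$ and $\gamma_{g_S}$. It shares a non-piece with $S'$, and so equals $S'$. In either case, $S'$ contains a terminal segment of $\gamma_{g_S}$ which is not a piece. This determines $S'$. The segment has positive length, because $g_S$ lies in two sheets. Thus $|S'|<|S|$.

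(2) An edge outside the spanning tree gives two geodesics as in Lemma~\ref{l:geodesics}(2), ending at its midpoint or at its farther endpoint. The sheet $S$ provided by that lemma contains the edge. Suppose that an endpoint $v$ lies in $N(S)$. Take one of the two geodesics passing through $v$, and let $u$ be the vertex where it enters $S$. Then $u$ and $v$ are joined by at most four pieces, well inside a ball which is a tree. So the geodesic from $u$ to $v$ is itself a concatenation of at most four pieces. This contradicts Lemma~\ref{l:geodesics}(2). Hence the edge is deep in $S$.
\end{proof}

\subsection{The groups}

We first extend $H$ centrally. Lift the voltages computably to $\mathrm{Heis}\times\bigcup_k\GL_k$, where $\mathrm{Heis}=\langle x,y\rangle$ is the Heisenberg group. The loops at $o$ of types $E_{1,1}\otimes x$ and $E_{1,1}\otimes y$ get the lifts $x$ and $y$, and we denote these loops by the same letters. A loop $\gamma\in\pi_1\Theta$ has lifted voltage $z^{\nu(\gamma)}$. This defines a $\Lambda$-invariant homomorphism $\nu\colon H_1(\Theta)\to\Z$.

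For $1\leq N\leq\infty$, let $T^N$ be the subgraph spanned by the levels up to $N$. Let $\wt H_N$ be the quotient of $\Pi\times\langle z\rangle$ by the relations $\gamma=z^{\nu(\gamma)}$ for $\gamma\in\pi_1T^N\cap\pi_1\Theta$. They include $[x,y]=z$. Note that $H_\infty=H$.

\begin{lem}\label{l:H}
Each $\wt H_N$ is a marked group, and $H_N$ is exact for finite $N$.
\end{lem}

\begin{proof}
The map $\bigoplus_SH_1(S)\to H_1(X)$ is onto by the definition of $X$. Suppose that finitely many non-zero cycles $c_S$ sum to zero, and take one with $|S|$ maximal. By Lemma~\ref{l:deep}(1), no other summand involves a deep edge of $S$. So $c_S$ is supported on the near edges, which form a forest. This is a contradiction, and the map is an isomorphism. Hence $\nu$ extends to an $H$-invariant homomorphism on $H_1(X)$. It follows that $z$ has infinite order in $\wt H_\infty$, and so in every $\wt H_N$.

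For finite $N$, the group $H_N$ is a free factor of the group defined by a connected covering of the finite graph $T^N$, with virtually abelian deck group. This covering satisfies $Gr'(1/6)$, and its pieces have bounded length. By \cite{Han}, the group it defines is hyperbolic relative to the deck group. A group which is hyperbolic relative to an exact subgroup is exact \cite{Oza}.
\end{proof}

Now we add the finite groups. Each edge of $X$ inherits a name, a type, a weight, a group $U_e$ and a character $\chi_e$ from $B$. For a sheet $S$, parametrized by $\Theta$, the maps $\mu\circ\iota_e$ on its edges $(e,\mu)$ define a homomorphism from the free product of their groups to $F$. This is onto: by (c) above, the images of the $\iota_e$ in a bundle span $F_\chi$, and each $F_k$ occurs as some $F_\chi$. Its kernel does not depend on the parametrization.

Let $\cU$ be the free product of the $U_e$ over all edges of $X$, modulo these kernels for all sheets. We obtain homomorphisms $j_S\colon F\to\cU$ and an action of $H$ on $\cU$. Put
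\[
\wt G_\infty=\cU\rtimes\wt H_\infty\ ,\qquad G=G_\infty=\cU\rtimes H\ .
\]

\begin{lem}\label{l:free}
Let $e_1,\ldots,e_q$ be the edges of $X$ with a given name which start at a non-private vertex $v$. Then the groups $U_{e_1},\ldots,U_{e_q}$ generate their free product in $\cU$. The same holds for the edges ending at $v$.
\end{lem}

\begin{proof}
Apply the previous subsection with $v_0=v$. A sheet containing $e_i$ has $g_S=v\in N(S)$, so the $e_i$ are not deep in any sheet. We construct a retraction $\phi\colon\cU\to U_{e_1}*\cdots*U_{e_q}$ which takes each $j_S(F)$ into a single factor.

Let $\phi$ be the identity on each $U_{e_i}$, and trivial on the group of every other edge that is not deep in any sheet. Now proceed by induction on $|S|$. A near edge of $S$ is either not deep in any sheet, or deep in the parent of $S$. So $\phi$ is already defined on its group. All these values lie in one factor. Indeed, if $S$ contains $v$, then it has no parent and contains at most one $e_i$. If it does not, then it contains no $e_i$, and the induction hypothesis applies to its parent.

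By Proposition~\ref{p:graph}(4), the groups of the near edges are linearly independent in $F$. So the given values extend to a linear map from $F$ to that factor. Use this map to define $\phi$ on the deep edges of $S$, which are deep in no other sheet. The relations of every sheet then hold.
\end{proof}

\section{Proof of Proposition~\ref{p:central}}\label{s:proof}

We begin with the presentations. The group $\wt G_\infty$ is generated by $\Pi$, $z$, and one group $U_e$ for each edge of $B$. Its relations are those of the $U_e$, the centrality of $z$, the relations of $\cU$ coming from one sheet, and those of $\wt H_\infty$. Since $T$ is computable, the relations of $\cU$ can be enumerated as products of $\Pi$-conjugates of elements of the $U_e$.

Let $\mathcal R_N$ consist of all these relations, except that we take only the relations of $\wt H_N$ in place of those of $\wt H_\infty$. Killing the $U_e$ maps the resulting group $\wt G_N$ onto $\wt H_N$. By Lemma~\ref{l:H}, it is a marked group, and it is tame for finite $N$. It remains to prove that $\beta_G=0$.

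Let $\mathcal H=\ell^2(X)\otimes\ell^2(\cU)$, where $\ell^2(X)$ refers to the vertices. Choose a lift $v_b\in X$ of each vertex $b$ of $B$. The unitary $\delta_{hv_b}\otimes\delta_u\mapsto\delta_{h^{-1}u}\otimes\delta_b$ identifies $\mathcal H$ with a finite sum of copies of $\ell^2(G)$. It identifies the $H$-equivariant kernels on $X$ of finite propagation, with values in $\C[\cU]$, with matrices over $\C[G]$. Let $\mathcal A$ be their closure, a matrix algebra over $\Cr G$. By Proposition~\ref{p:graph}(2), it contains the operators
\[
A_a=\sum_{e\subset X\text{ of type }a}w_e\,E_{s(e),t(e)}\otimes p_{\chi_e}\qquad(a\in\cW)\ .
\]
We compare them with a representation of $\cB$. Fix a base vertex $v_0$ as in Section~\ref{s:sheets}.

\emph{The deep edges.} For a parametrized sheet $S$, let $F\rtimes\Lambda$ act on $\ell^2(\Lambda;\ell^2(\cU))$ by
\[
(\rho_S(\lambda)\xi)(\mu)=\xi(\mu\lambda)\ ,\qquad(\rho_S(f)\xi)(\mu)=j_S(\mu f)\,\xi(\mu)\ .
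\]
Identify $\ell^2(S)\otimes\ell^2(\cU)$ with $\ell^2(T)\otimes\ell^2(\Lambda;\ell^2(\cU))$. The part $A_a^S$ of $A_a$ coming from the edges of $S$ is then exactly $\rho_S(\hat a)$.

Let $V_S$ be defined like $V$, but with the image of $N(S)$ removed from each level. Proposition~\ref{p:graph}(4) gives $\|V-V_S\|\leq\sqrt2\,\epsilon$. Together with Proposition~\ref{p:graph}(1), this yields
\begin{equation}\label{e:sheet}
\|A_a^S-V_S\rho_S(a)V_S^*\|\leq4\epsilon\ .
\end{equation}
The range of $V_S\otimes1$ is supported on $D(S)$, and these sets are disjoint. Therefore
\[
\rho(a)=\bigoplus_SV_S\rho_S(a)V_S^*
\]
defines a representation of $\cB$ on $\mathcal H$. Compressing \eqref{e:sheet} to $D(S)$, we see that the part of $A_a$ coming from deep edges is within $4\epsilon$ of $\rho(a)$.

\emph{The forest.} Let $R$ be the rest of $A_a$. Its edges have a non-private endpoint, so they have weight $1/d$ and use at most $d$ names, and their projections $p_{\chi_e}$ have trace $2^{-r}$. We claim that
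\begin{equation}\label{e:star}
\Bigl\|\sum p_{\chi_e}\Bigr\|\leq2\ ,
\end{equation}
where the sum runs over such edges with a given name starting at a given vertex, or ending there. At a private vertex there is at most one term. At any other vertex the terms are freely independent by Lemma~\ref{l:free}. The product of two free projections of trace $\tau\leq1/2$ has norm $2\sqrt{\tau(1-\tau)}$, which here is at most $2^{1-r/2}$. There are at most $2^{r/2-1}$ terms, so the matrix of their pairwise products has norm at most $2$. This proves \eqref{e:star}.

By Lemma~\ref{l:deep}(2), the edges of $R$ belong to the spanning tree. Write $R=R_1+R_2$, where $R_1$ consists of those pointing away from $v_0$. These have distinct terminal vertices. Hence $R_1R_1^*$ is diagonal, and by \eqref{e:star} its entries have norm at most $2d/d^2$. The same holds for $R_2^*R_2$. Thus $\|R\|\leq2\sqrt{2/d}\leq\epsilon$, and
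\[
\|A_a-\rho(a)\|\leq5\epsilon\leq\epsilon_0\qquad\text{for all }a\in\cW\ .
\]

\emph{The Bott class.} A vertex of $X$ over $o$ is private. So it lies in exactly one sheet $S$, and it belongs to $D(S)$. Consequently $\rho(E_{1,1}\otimes x)$ and $\rho(E_{1,1}\otimes y)$ are exactly the elements $x,y\in G$, placed in the corner of $\mathcal A$ belonging to $o$. Thus $\mathcal A$ contains $\rho(C^*\Z^2)$, and $\rho_*\beta$ corresponds to $\beta_G$ under $K_0(\mathcal A)\cong K_0(\Cr G)$. Corollary~\ref{c:near} now gives $\beta_G=0$. This proves Proposition~\ref{p:central}, and with it the results of Section~\ref{s:intro}. \qed

\end{document}
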